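\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmks}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}
\newcommand{\Zl}{\Z_\ell}\newcommand{\Ql}{\Q_\ell}
\newcommand{\sX}{\mathcal X}\newcommand{\sY}{\mathcal Y}
\newcommand{\sN}{\mathcal N}\newcommand{\Xt}{\widetilde X}
\newcommand{\Sec}{\mathrm{Sec}}\newcommand{\NS}{\mathrm{NS}}
\newcommand{\gen}[1]{\langle #1\rangle}
\title{The section conjecture for curves with two moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
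Let $K$ be a finitely generated extension of an arbitrary field $k$ of characteristic~$0$. We prove Grothendieck's section conjecture, and its geometrically pro-$\ell$ form, for every smooth proper curve of genus at least~$2$ over~$K$ whose moduli have transcendence degree at least~$2$ over~$k$. When $k$ is algebraically closed, this hypothesis is optimal.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a field of characteristic~$0$, let $K$ be a finitely generated extension of~$k$, and let $X$ be a smooth proper geometrically connected curve of genus $g\geq 2$ over~$K$. Every rational point of $X$ splits the exact sequence
$$1\longrightarrow \pi_1(X_{\bar K})\longrightarrow \pi_1(X)\longrightarrow G_K\longrightarrow 1 .$$
This defines a map $X(K)\to\Sec(X/K)$ to the set of continuous sections modulo conjugation by $\pi_1(X_{\bar K})$. Grothendieck~\cite{Gro} conjectured that it is bijective when $K$ is finitely generated over~$\Q$. Some hypothesis is needed: if $K$ is the function field of a complex curve, then $G_K$ is free and sections abound.

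In positive transcendence degree, the known results are either conditional or concern special curves. Sa\"{\i}di~\cite{Sai} and Bresciani~\cite{Bre} reduced the conjecture to the case of number fields, under further hypotheses. For constant curves over a sub-$p$-adic field~$k$, Mochizuki's theorem~\cite{Mo1} accounts for the sections which induce open homomorphisms. Hain~\cite{Hai} proved that the generic curve of genus $g\geq5$ has no section if some $\ell$-adic cyclotomic character of~$k$ has infinite image. Li, Litt, Salter and Srinivasan~\cite{LLSS} obstructed sections of generic curves with certain reduction types. Recently, Luo and Watanabe~\cite{LW1} proved the conjecture for the generic pointed curve of genus $g\geq 3$, with $k$ finitely generated over~$\Q$; see~\cite{LW2} for further examples. (A proof of the $p$-adic section conjecture has been announced in~\cite{OAI}. We shall not use it.)

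Define the \emph{variation} of $X$ over $k$ to be the dimension of the closure of the image of $\mathrm{Spec}(K)$ in the coarse moduli space $M_{g,k}$. In this paper we prove that \emph{the map $X(K)\to\Sec(X/K)$ is bijective whenever $X$ has variation at least~$2$} (Theorem~\ref{main}). Taking $k=\Q$, we obtain Grothendieck's conjecture for every curve whose field of moduli has transcendence degree at least~$2$. But no arithmetic hypothesis is made on~$k$, and the essential case is $k=\C$. For algebraically closed~$k$, the condition on the variation is also necessary if bijectivity is to persist over finite extensions of~$K$ (Corollary~\ref{sharp}).

The theorem reduces to the case of a family of stable curves over a complex projective surface~$B$, where we construct the point from its cohomology class. In \S\ref{secboundary} we show that, locally on~$B$, any section~$s$ looks like a holomorphic section of a suitable nodal model. Over arithmetic fields, fixed points on dual graphs are obtained from the Galois action (see for instance~\cite{PS}). Here we use instead the Hodge index theorem and a pro-$\ell$ form, proved in \S\ref{secmono}, of Shiga's theorem~\cite{Shi} on the irreducibility of monodromy.

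In \S\ref{secclass} we attach to $s$ a class $\alpha$ on the projective threefold underlying the family. It is a relative version of the cycle class with compact supports of Esnault and Wittenberg~\cite{EW}, and it satisfies the quadratic relations which they found. Because $B$ is a surface, these relations force $\alpha$ to have Hodge type $(1,1)$. This step is a cohomological counterpart of Siu's rigidity argument for harmonic maps~\cite{Siu}. The relations also show that $\alpha$ is annihilated by a nef and big class, which plays the part of the N\'eron--Tate height with origin~$s$. This class must then be numerically trivial on a horizontal divisor, and that divisor is the rational point. The reduction to this situation is carried out in \S\ref{secmain}.

\medskip
{\it Notation.} We fix a prime $\ell$. For a nonempty set of primes~$\Sigma$, we let $\pi_1^\Sigma(X)$ be the quotient of $\pi_1(X)$ in which $\pi_1(X_{\bar K})$ is replaced by its maximal pro-$\Sigma$ quotient, and we define $\Sec^\Sigma(X/K)$ accordingly. We write $\pi_1^\ell$ if $\Sigma=\{\ell\}$, and use the same notation for families. A \emph{neighbourhood} of a section is a finite \'etale cover corresponding to an open subgroup which contains its image. By de Franchis's theorem it has the same variation as~$X$. The closed subgroup generated by $h$ is denoted $\gen h$. Over~$\C$ we omit Tate twists.

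\section{Monodromy of non-isotrivial curves}\label{secmono}

\begin{prop}\label{irred}
Consider a non-isotrivial smooth proper family of connected curves of genus $\geq2$ over a smooth connected complex curve~$S$. Let $\Delta$ be the pro-$\ell$ fundamental group of a fibre. If $h\in\Delta$ and $h\neq1$, the conjugacy class of $h$ has infinite orbit under $\pi_1(S)$.
\end{prop}

\begin{proof}
Suppose the orbit is finite. We may assume that $S$ is affine and that the fibre is very general. Let $Y$ range over the covers of the fibre corresponding to the open subgroups $\Delta_Y$ which contain~$h$. These intersect in $\gen h\simeq\Zl$, so $h$ has nonzero class in $H_1(Y_0,\Zl)$ for some~$Y_0$. We only consider covers which dominate~$Y_0$.

After replacing $S$ with a finite \'etale cover, $Y$ extends to a non-isotrivial family $\sY\to S$ and, as $\pi_1(S)$ is free, the map $\pi_1^\ell(\sY)\to\pi_1(S)$ has a section $\sigma$ which centralises~$h$. Let $F_Y\subseteq H^1(Y,\Q)$ be the space of vectors with finite monodromy orbit. We may assume that $\pi_1(S)$ fixes them. It is a Hodge substructure~\cite[\S4.1]{Del}, so the intersection form is nondegenerate on it, and $F_Y\neq H^1(Y,\Q)$ by Torelli's theorem. The Poincar\'e dual $u_Y$ of $h$ is a nonzero element of $F_Y\otimes\Ql$.

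\begin{lem}
There is a finite morphism $p_Y\colon Y\to C_Y$ onto a smooth curve which is surjective on $H_1(-,\Z)$ and satisfies $F_Y=p_Y^*H^1(C_Y,\Q)$.
\end{lem}

\begin{proof}
If $\dim F_Y=2$, take the corresponding elliptic quotient of the Jacobian, with connected kernel. Assume $\dim F_Y\geq4$.

Let $W=\{w\in F_Y\otimes\Ql : w(h)=0\}$. Each $w\in W$ extends to a homomorphism $\tilde w\colon\pi_1^\ell(\sY)\to\Ql$ which vanishes on the image of~$\sigma$. Together these define an extension of representations $0\to W^\vee\to M\to\Ql\to0$, in which $1$ has a lift fixed by $h$ and by~$\sigma$. Hence the class of $h$ lifts to a $\sigma$-invariant class in $H_1(Y,M)\simeq H^1(Y,M)$. As $S$ is an affine curve, this class extends to $H^1(\sY,M)$. The image $\tilde u\in H^1(\sY,\Ql)$ of the extension restricts to $u_Y$ and is killed by the connecting map. In other words, $\tilde u\cup\tilde w=0$ for all $w\in W$.

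Choose an embedding $\Ql\subset\C$ for which $u_Y^{1,0}\neq0$. Then $W\otimes\C$, the orthogonal of $u_Y$, does not contain $F_Y^{0,1}$, so it projects onto $F_Y^{1,0}$. Deligne's splitting $H^*(\sY,\C)=\bigoplus I^{p,q}$ is multiplicative. The components of $\tilde u$ and $\tilde w$ in $F^1$ are closed logarithmic $1$-forms, and their product vanishes as a form, since logarithmic $2$-forms inject into cohomology. Thus $F_Y^{1,0}$ consists of restrictions of closed rational $1$-forms on $\sY$ which are pointwise proportional.

As in the Castelnuovo--de Franchis lemma, these forms are pulled back from a curve $C_Y$ by a rational map $\sY\dashrightarrow C_Y$: the function field of $C_Y$ is the algebraic closure in $\C(\sY)$ of the field generated by the ratio of two independent such forms. It follows that $F_Y=p_Y^*H^1(C_Y,\Q)$. Finally, $p_Y$ does not factor through a nontrivial \'etale cover of $C_Y$, since the larger $H^1$ of that cover would lie in~$F_Y$.
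\end{proof}

The curve $C_Y$ is the image of $Y$ in the quotient of its Jacobian determined by $F_Y$, so it is functorial in~$Y$. Let $d_Y=\deg p_Y$. Fix an integral class $w\in F_{Y_0}$ with $w(h)\neq0$. On $Y$, both $w$ and $u_Y$ come from $H^1(C_Y,\Zl)$, so $d_Y$ divides $w(h)$ in~$\Zl$. We may therefore choose $Y$ so that the $\ell$-adic valuation of $d_Y$ is maximal.

Let $Z\to Y$ be a connected \'etale $\Z/\ell$-cover with $h\in\Delta_Z$. The quotient of $C_Z$ by $\Z/\ell$ lies between $Y$ and $C_Y$ and has the same genus as $C_Y$, so it equals~$C_Y$. If $\Z/\ell$ acted trivially on $C_Z$, we would have $d_Z=\ell d_Y$. Hence $Z$ is the normalised pullback of the possibly ramified cover $C_Z\to C_Y$, and $d_Z=d_Y$.

These covers $Z$ are classified by a subspace of $H^1(Y,\Z/\ell)$ of dimension at least $2g(Y)-1$. If $g(C_Y)=1$, then some $C_Z\to C_Y$ is ramified; replacing $Y$ with $Z$, we may assume $g(C_Y)\geq2$. Let $r$ be the number of points of $C_Y$ whose fibre is divisible by~$\ell$. The covers $C_Z\to C_Y$ ramify only at these points, so $2g(Y)-1\leq 2g(C_Y)+r$. But $d_Y\geq2$, and the Riemann--Hurwitz formula gives $2g(Y)-2\geq 2(2g(C_Y)-2)+r\geq 2g(C_Y)+r$. This is a contradiction.
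\end{proof}

\section{Sections along the boundary}\label{secboundary}

In \S\ref{secboundary} and \S\ref{secclass}, $K$ is the function field of a complex surface, $X$ has variation~$2$ over~$\C$, and $s$ is a section of $\pi_1^\ell(X)\to G_K$. We denote the kernel by~$\Delta$.

\begin{defn}
A \emph{model} of $X$ consists of a smooth projective surface $B$ whose function field $K'$ is finite over~$K$, a stable curve $f\colon\sX\to B$ with generic fibre $X_{K'}$, and a simple normal crossings divisor $D\subset B$. We require $f$ to be smooth over $B\setminus D$, and $D$ to contain the finitely many curves contracted by $B\to\overline M_g$.
\end{defn}

Models exist by stable reduction, and any given divisorial valuation of $K'$ can be made a component of~$D$. We fix a model and let $\omega$ be the class of its relative dualising sheaf. By \cite[Theorem~0.4]{Kee}, $\omega$ is nef and $\omega^3>0$. By the same theorem, for a non-isotrivial, generically smooth family of stable pointed curves over a projective curve, the cotangent line at any marked point has positive degree.

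We also use the following form of the Hodge index theorem. If $\Theta$ is a nef class on a smooth projective threefold with $\Theta^3>0$, then for real divisor classes $Z$ and~$H$,
\begin{equation}\label{hodgeindex}
\Theta^2Z=0\ \text{ and }\ \Theta Z^2\geq0\quad\Longrightarrow\quad \Theta ZH=0 .
\end{equation}

\subsection{The local picture}
Let $b\in B$, let $N$ be a small polydisc around~$b$, and let $t_j$ be equations for the components of $D$ through~$b$. The pro-$\ell$ completion $I$ of $\pi_1(N\setminus D)$ is a free $\Zl$-module on the meridians~$\gamma_j$. The pro-$\ell$ completion $\Pi_b$ of $\pi_1(f^{-1}(N\setminus D))$ is an extension of $I$ by~$\Delta$. It acts on the inverse limit $\Xt_b$ of the fibres over $b$ of the normalisations of $f^{-1}(N)$ in the corresponding covers. The dual graph $T$ of $\Xt_b$ is a pro-$\ell$ tree with compact set of edges. The following facts are standard; see \cite[\S1]{Mo2} and~\cite{HM}.

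\begin{itemize}
\item[(a)] The stabiliser of a vertex $v$ is $\Delta_v\times i_v(I)$. Here $\Delta_v\subseteq\Delta$ is the pro-$\ell$ fundamental group of the corresponding component of $\sX_b$ minus the nodes, and $i_v\colon I\to\Pi_b$ is induced by a local section of $f$ through it. The stabiliser of a smooth point of the component $v$ is $i_v(I)$.
\item[(b)] Let $e$ be an edge from $v$ to $v'$, above a node $zw=\prod t_j^{m_j}$, where $z$ is a coordinate on the branch of~$v$. Its stabiliser is $\gen{c_e}\times i_v(I)$, where $c_e\in\Delta$ is the vanishing cycle along which $z$ winds once. One has $i_{v'}=i_vc_e^{m_e}$, where $m_e\colon I\to\Zl$ sends $\gamma_j$ to~$m_j$.
\item[(c)] For distinct edges, the groups $\gen{c_e}$ intersect trivially and do not commute.
\end{itemize}

We need three results on pro-$\ell$ groups acting on pro-$\ell$ trees \cite[\S3]{RZ}. A nonempty fixed set is a subtree. The quotient of the group by the closed subgroup generated by the vertex stabilisers is free pro-$\ell$. If no vertex is fixed, there is a unique minimal invariant subtree. We also use that in a subtree of $T$ with more than one vertex, every vertex lies on an edge.

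\begin{lem}\label{star}
Let $J\subseteq I$ be a closed subgroup on which no $m_e$ vanishes, and let $\sigma\colon J\to\Pi_b$ be a section which fixes an edge. Then either $\sigma=i_v|_J$ for a unique vertex~$v$, or this holds for no vertex and $\sigma$ fixes exactly one edge.
\end{lem}

\begin{proof}
Let $A$ be the fixed subtree. Call a vertex $v$ central if $\sigma=i_v|_J$; this is a closed condition. By (c), a noncentral vertex of $A$ lies on exactly one edge of~$A$. By (b), no edge has two central ends.

The edges of $A$ with no central end form an open set. Any nonempty compact open subset of it, together with its ends, is a union of connected components of~$A$ which is open and closed, hence is all of~$A$. So if such an edge exists, it is the only edge of~$A$. Otherwise, collapsing each edge onto its central end maps $A$ continuously onto the set of central vertices. As $A$ is connected, this set is a point.
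\end{proof}

\begin{lem}\label{detect}
Let $(\widetilde C,\Pi)$ be either $(\Xt_b,\Pi_b)$, or a component $v$ of $\Xt_b$ with the group~$\Delta_v$. If $\tau\in\Pi$ has no fixed point on $\widetilde C$, there is an open subgroup $\Pi_0\ni\tau$ such that $\gen\tau\cap\Pi'$ injects into $H_1(\widetilde C/\Pi',\Zl)$ for every open $\Pi'\subseteq\Pi_0$.
\end{lem}

\begin{proof}
Choose an open normal subgroup $\Pi_1$ such that $\tau$ has no fixed point on $\widetilde C/\Pi_1$, and put $\Pi_0=\Pi_1\gen\tau$. The cover $\widetilde C/\Pi_1\gen{\tau^\ell}\to\widetilde C/\Pi_0$ is \'etale of degree~$\ell$. Hence $\tau$ has nonzero image in $H_1(\widetilde C/\Pi_0,\Zl)$, and this group is torsion-free.
\end{proof}

\subsection{Vanishing of residues}
Let $P\subset B$ be a prime divisor, $b$ a general point of $P$, $\gamma$ a meridian of~$P$, and $\tau=s(\gamma)$. The decomposition group $G_P\subset G_{K'}$ acts on $T$ through~$s$, and it centralises~$\tau$. If $P\not\subset D$, then $\tau=i_v(\gamma)h$, where the conjugacy class of $h\in\Delta$ is fixed by the monodromy along~$P$. By Proposition~\ref{irred}, $h=1$. By purity, $s$ therefore comes from a section over $\pi_1(B\setminus D)$, and it induces $s\colon I\to\Pi_b$ for every $b\in B$.

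Now let $P\subset D$. The \emph{residue} $u_P\in H_1(\sX_b,\Zl)=H_1(f^{-1}(N),\Zl)$ is the image of~$\tau$. Let $E$ be an irreducible component of $f^{-1}(P)$. Its normalisation, marked by the preimages of the double curves, is a family of stable pointed curves over a finite \'etale cover of~$P$. Let $C^\circ$ be its general fibre minus the marked points. Intersecting loops of $C^\circ$ with $u_P$ defines a class $\rho_E\in H^1(C^\circ,\Zl)$.

We call $E$ \emph{constant} if this family of pointed curves is isotrivial. All of its fibres are then smooth, and it becomes a product over a connected finite \'etale cover $\Lambda\to P$. Each point of $C^\circ$ gives a map from $\Lambda$ to the smooth locus of~$f$, which we call a \emph{leaf} of~$E$.

\begin{lem}\label{negative}
Let $Z=\sum a_EE$ be a combination of constant components with real coefficients $a_E\geq0$. If $Z\cdot\Lambda\geq0$ for the leaves $\Lambda$ of every $E$ with $a_E>0$, then $Z=0$.
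\end{lem}

\begin{proof}
We take strict transforms on a resolution of $\sX$ which leaves the smooth locus unchanged. The $1$-cycle $\omega E$ is numerically a positive multiple of a leaf of~$E$, and $\omega$ has degree $0$ on leaves. Hence $\omega^2Z=0$ and $\omega Z^2\geq0$. By~\eqref{hodgeindex}, $\omega ZH=0$ for ample~$H$, so $Z=0$.
\end{proof}

\begin{lem}\label{local}
If $E$ is not constant, then $\rho_E=0$.
\end{lem}

\begin{proof}
Assume $\rho_E\neq0$. It suffices to find a vertex $v$ above $E$ and an element $h\neq1$ of~$\Delta_v$, lying in no edge group, whose conjugacy class has finite orbit under the monodromy of~$E$. Indeed, by Lemma~\ref{detect}, a power of $h$ then survives in the fundamental group of the compactification of a characteristic $\ell$-cover of~$C^\circ$. We may take this cover to have genus $\geq2$ and to ramify at all the marked points. By Proposition~\ref{irred} it is isotrivial, and therefore $E$ is constant.

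As $u_P\neq0$, no nontrivial element of $\gen\tau$ fixes a point of~$\Xt_b$. Suppose first that some $\tau^q$, $q\geq1$, fixes a vertex~$v$. Then $\tau^q=i_v(\gamma^q)h$, where $h\neq1$ lies in no edge group. The class $qu_P$ is that of~$h$, so $v$ lies above~$E$. As $v$ is the only fixed vertex, $s(G_P)$ fixes $v$ and centralises~$h$, as desired.

There remains the case where $\gen\tau$ acts freely on~$T$. Let $A$ be its minimal subtree. The union of the components of $\Xt_b$ indexed by $A$ is connected and stable under~$\tau$, so $u_P$ is carried by its image in~$\sX_b$. Hence $A$ has vertices above~$E$. One of them, say~$v$, lies on two distinct edges $e,e'$ of~$A$. Otherwise, after subdividing the edges, we could retract this open and closed set of vertices along their half-edges and obtain a smaller invariant subtree.

Let $\Gamma$ be the image in $\mathrm{Aut}(\Delta)$ of an open subgroup of $s(G_P)$ containing~$\tau$, small enough that $\Gamma$ is pro-$\ell$ and acts trivially on the dual graph of~$\sX_b$. By (c), $\Gamma$ acts on~$T$. Let $R\subseteq\Gamma$ be generated by the vertex stabilisers. The fixed tree of a vertex stabiliser is $\tau$-invariant, so it contains~$A$. Thus $R$ fixes $A$ and $R\cap\gen\tau=1$. The free pro-$\ell$ group $\Gamma/R$ then has nontrivial centre, so it is~$\Zl$. Hence $R\gen\tau$ is open in~$\Gamma$, which means that $R$ induces a subgroup of finite index of the monodromy of~$E$.

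Now $R$ centralises $c_e$ and $c_{e'}$, which generate a free pro-$\ell$ subgroup of rank~$2$ of~$\Delta_v$. Take $h\neq1$ in the second derived subgroup of the latter. It lies in no edge group, since edge groups inject into the maximal metabelian quotient of~$\Delta_v$.
\end{proof}

\begin{prop}\label{residues}
One has $u_P=0$ for every component $P$ of~$D$.
\end{prop}

\begin{proof}
Embed $\Zl$ in~$\C$. For each isomorphism class of smooth stable pointed curves, choose a norm on $H^1(C^\circ,\C)$ invariant under the finite group $\mathrm{Aut}(C^\circ)$. Put $a_E=\|\rho_E\|$ if $E$ is constant, and $a_E=0$ otherwise.

Let $\Lambda$ be a leaf of a constant component $E$ above~$P$. Pull back a tubular neighbourhood of $P$ to a disc bundle $N$ over~$\Lambda$, let $N^\circ$ be the complement of the preimage of~$D$, and extend the leaf to a continuous section $\xi$ over~$N$. A loop $\lambda$ in $C^\circ$ defines a homology class of the fibres over $N^\circ$ which is invariant under monodromy. Intersecting it with the cocycle $s\,\xi_*^{-1}$ yields a class in $H^1(N^\circ,\C)$. The residue of this class along a branch of a component $P'$ of $D$ is $u_{P'}\cdot\lambda$, and its divisor of residues has degree $0$ on~$\Lambda$. Therefore
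$$(P\cdot\Lambda)\,\rho_E(\lambda)+\sum_p\rho_{E(p)}(\lambda)=0 .$$
Here $p$ ranges over the points of $\Lambda$ above the crossings of~$D$, and $E(p)$ is the component through $\xi(p)$ above the other branch. If $E(p)$ is not constant, its term vanishes by Lemma~\ref{local}. If it is constant, its fibre is the same pointed curve as that of~$E$. By the triangle inequality, $(P\cdot\Lambda)a_E+\sum_p a_{E(p)}\geq0$.

Lemma~\ref{negative} now shows that all $\rho_E$ vanish. As the loops in the smooth locus of $\sX_b$ span $H^1(\sX_b,\Zl)$, we conclude that $u_P=0$.
\end{proof}

\begin{cor}\label{fixed}
Let $b\in B$. If $\sX_b$ is smooth, then $s|_I=i_v$. Otherwise $s(I)$ fixes an edge $e$ of~$T$, so that $s|_I=i_vc_e^{\,n}$ for some homomorphism $n\colon I\to\Zl$.
\end{cor}

\begin{proof}
For any divisorial valuation of $K'$, the element $\tau=s(\gamma)$ has a fixed point on the corresponding curve~$\Xt$. Otherwise, by Lemma~\ref{detect}, a model of a sufficiently small neighbourhood of $s$ would have a nonzero residue, contrary to Proposition~\ref{residues}. In view of (a), this settles every case except that of a singular fibre above a crossing of~$D$.

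In that case, $\gamma_1\gamma_2$ and $\gamma_1^2\gamma_2$ are meridians of exceptional divisors above~$b$, which have the same tree~$T$. So each of their images under $s$ fixes an edge. Apply Lemma~\ref{star} to $\gen{\gamma_1\gamma_2}$. If exactly one edge is fixed, the abelian group $s(I)$ fixes it. If $s(\gamma_1\gamma_2)=i_v(\gamma_1\gamma_2)$, then $s(I)$ fixes~$v$. The element $s(\gamma_1^2\gamma_2)$ then fixes an edge at~$v$, and so does~$s(I)$.
\end{proof}

\subsection{Positions on the nodes}
One should think of $s$ in Corollary~\ref{fixed} as the section $z=\prod t_j^{n(\gamma_j)}$. We now show that the exponents make sense.

\begin{prop}\label{positions}
In Corollary~\ref{fixed}, each $n(\gamma_j)$ is a rational number between $0$ and $m_e(\gamma_j)$.
\end{prop}

\begin{proof}
If $m_e(\gamma_j)=0$, then $n(\gamma_j)=0$. Indeed, by Corollary~\ref{fixed} applied at a nearby point of the divisor $t_j=0$, the element $c_e^{n(\gamma_j)}$ is trivial or lies in the group of another edge, and we apply~(c).

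Let $\sN$ be the reduced curve which parametrises the nodes of the fibres of $f$ together with an ordering of their branches. Its irreducible components $\sN_k$ are \'etale over components $P_k$ of~$D$. Let $m_k>0$ be the thickness of the node along~$\sN_k$, and let $\psi_k,\psi_k'\geq0$ be the degrees on $\sN_k$ of the cotangent lines to the two branches. Put $Q_{kk}=P_k\cdot\sN_k$, and $Q_{jk}=\#(\sN_j\cap\sN_k)$ for $j\neq k$. The equation of the node gives the usual relation
\begin{equation}\label{thickness}
\sum_jQ_{kj}m_j=-\psi_k-\psi_k'\leq0 .
\end{equation}

We claim that $Q$ is negative definite. If not, Zariski's lemma shows that equality holds in~\eqref{thickness} throughout some connected component $\sN'$ of~$\sN$. For $\sN_k\subset\sN'$, the component $E_k$ which carries the first branch is then constant, as $\psi_k=0$. Let $a_E$ be the largest $m_k$ with $\sN_k\subset\sN'$ and $E_k=E$, or $0$ if there is none. Choose $k$ achieving this maximum and a leaf $\Lambda$ of $E$ which covers~$\sN_k$. Then
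$$\Bigl(\sum a_{E'}E'\Bigr)\cdot\Lambda\geq\deg(\Lambda/\sN_k)\sum_jQ_{kj}m_j=0,$$
contrary to Lemma~\ref{negative}. This proves the claim.

Call $\sN_k$ \emph{occupied} if, at a general point of~$P_k$, we are in the second case of Lemma~\ref{star} and the fixed edge lies above~$\sN_k$. Let $n_k\in\Zl\setminus\{0,m_k\}$ be the corresponding exponent. Form the punctured disc bundle $N^\circ$ over $\sN_k$, as in the proof of Proposition~\ref{residues}. The meridian of $P_k$ is central in $\pi_1(N^\circ)$, so $s(\pi_1(N^\circ))$ fixes the edge. Thus $s$ takes values in the fibrewise pro-$\ell$ fundamental group of the bundle of annuli around the node.

On this bundle of annuli, $z$ is a nowhere vanishing section of the pullback of the tangent line to the first branch, which has degree $-\psi_k$ on~$\sN_k$. Divide $z$ by a meromorphic section of this line and pull back its winding number by~$s$. Expressing that the divisor of residues of the resulting class has degree $0$ on~$\sN_k$, we get
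$$\sum_{j\text{ occupied}}Q_{kj}n_j=-\psi_k-r_k .$$
Here $r_k$ is the sum of the exponents at the remaining crossings. Each of these is $0$ or a thickness, so $r_k$ is an integer $\geq0$.

The matrix of this system is negative definite with nonnegative off-diagonal entries, so its inverse has nonpositive rational entries. Hence the $n_k$ are rational and $\geq0$. Exchanging the branches gives $m_k-n_k\geq0$.
\end{proof}

\begin{prop}\label{goodmodel}
There exist a model for which $K'/K$ is Galois, a family of nodal curves $\sX'\to B$ obtained by modifying~$\sX$, and an open subset $U$ of the smooth locus of $\sX'\to B$, all equivariant under $\mathrm{Gal}(K'/K)$, with the following properties for every $b\in B$.
\begin{itemize}
\item[(i)] The fibre $U_b$ is one irreducible component of $\sX'_b$ minus the nodes.
\item[(ii)] A local section through $U_b$ induces a homomorphism $I\to\Pi_b$ conjugate to $s|_I$, whose centraliser in $\Delta$ is the pro-$\ell$ fundamental group of~$U_b$.
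\end{itemize}
\end{prop}

\begin{proof}
Adjoin suitable roots of local equations of the components of~$D$, pass to a Galois closure, and resolve equivariantly. The exponents for the new model are obtained by composing $n$ with the maps between the groups~$I$, so they are now integers with $0\leq n(\gamma_j)\leq m_e(\gamma_j)$.

If $s|_I=i_v$ for some~$v$, we leave $\sX$ unchanged near~$\sX_b$ and let $U_b$ be given by the component under~$v$. Otherwise, by Lemma~\ref{star}, $s(I)$ fixes a unique edge, and at the node under it we blow up the ideal $(z,t^n)$, where $t^n=\prod t_j^{n(\gamma_j)}$. This is also the blow-up of $(w,t^{m-n})$. It inserts a projective line with coordinate $z/t^n$ into the fibre, and we let $U_b\simeq\C^*$ be given by this line. At a nearby point~$b'$, the section and its exponents are obtained by restriction, and the blow-up is trivial if the restriction of $n$ is $0$ or that of~$m_e$. These canonical modifications therefore glue to a proper algebraic space~$\sX'$.

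By Lemma~\ref{star}, a local section through a smooth point of $\sX'_b$ induces a conjugate of $s|_I$ if and only if it passes through~$U_b$. This condition persists at nearby points, so $U$ is open. By the same lemma, the centraliser of $s(I)$ in $\Delta$ fixes $v$, respectively~$e$, so it equals~$\Delta_v$, respectively~$\gen{c_e}$.
\end{proof}

\section{Cycle classes and Hodge theory}\label{secclass}

We keep the model of Proposition~\ref{goodmodel} and write $f$ for all maps to~$B$. The pullback of $\omega$ is the relative dualising class of~$\sX'$. The next construction, and the relations it yields, adapt \cite[\S2, Lemma~3.5 and \S4.4]{EW} to the morphism $U\to B$.

\begin{prop}\label{class}
There is a canonical class $\alpha\in H^2_c(U,\Zl)$ such that $f_*\alpha=1$ and
\begin{align}
\alpha\gamma&=\alpha\cdot f^*f_*(\alpha\gamma)\quad\text{for all }\gamma\in H^2(U,\Zl),\label{R1}\\
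\alpha^2&=-\alpha\omega .\label{R2}
\end{align}
\end{prop}

\begin{proof}
For each neighbourhood $Y$ of~$s$, let $V_Y$ be the locus where the normalisation of $U$ in $Y_{K'}$ is \'etale over~$U$. The transition maps between the $V_Y$ are \'etale. The points of $V_Y$ above a point of $U_b$ are the fixed points of $I$ on the fibre of~$Y$, for the action defined by a local section $\xi$ through that point. In the limit over~$Y$, they form the set of elements of $\Delta$ which conjugate $s|_I$ to~$\xi_*$. By Proposition~\ref{goodmodel}, the inverse limit of the finite covers $V_{Y,b}\to U_b$ is therefore the maximal pro-$\ell$ cover of~$U_b$. The latter is acyclic with coefficients in~$\Z/\ell^n$.

By Poincar\'e duality on the fibres, the trace maps $Rf_{V_Y!}\Z/\ell^n[2]\to\Z/\ell^n$ induce an isomorphism of pro-objects on each stalk. The cohomology sheaves are locally constant along the finitely many strata of $(B,D)$. Hence $f_*$ induces isomorphisms
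$$\varprojlim_Y H^{q+2}_c(V_Y,\Zl)\xrightarrow{\ \sim\ }H^q(B,\Zl)\xleftarrow{\ \sim\ }\varprojlim_Y H^{q+4}_c(V_Y\times_BV_Y,\Zl),$$
the second one by the K\"unneth formula. Let $(\alpha_Y)$ correspond to $1\in H^0(B,\Zl)$, and put $\alpha=\alpha_X$.

The families $(\alpha_Y\gamma)$ and $(\alpha_Yf^*f_*(\alpha\gamma))$ have the same image in $H^2(B,\Zl)$, whence~\eqref{R1}. If $\delta$ is the diagonal, the families $(\alpha_Y\boxtimes\alpha_Y)$ and $(\delta_*\alpha_Y)$ both map to~$1$, so $\alpha\boxtimes\alpha=\delta_*\alpha$. Restricting to the diagonal gives~\eqref{R2}.
\end{proof}

Let $\nu\colon V\to\sX'$ be a birational morphism from a smooth projective threefold. We extend $\alpha$ by zero to $\sX'$ and pull it back to~$V$. Then \eqref{R2} holds on~$V$, and \eqref{R1} holds for every class on $V$ whose restriction to $\nu^{-1}(U)$ comes from~$U$. This includes the classes of holomorphic $2$-forms and their conjugates, since $U$ is smooth. Products of top degree on $V$ or on $B$ will be identified with numbers.

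\begin{prop}\label{hodge}
The class $\alpha$ belongs to $\NS(V)\otimes\Ql$.
\end{prop}

\begin{proof}
It suffices to show that $\alpha$ has type $(1,1)$ for every embedding $\Ql\subset\C$. Indeed, write $\alpha=\sum c_i\alpha_i$, with rational classes $\alpha_i$ and with $c_1,\dots,c_r\in\Ql$ linearly independent over~$\Q$. The images of $(c_i)$ under the embeddings span~$\C^r$, so the $\alpha_i$ will be Hodge classes.

Fix an embedding, and let $\alpha=\varphi+\gamma+\varphi'$ be the decomposition into types $(2,0)$, $(1,1)$ and $(0,2)$. By complex conjugation it is enough to prove that $\varphi=0$. Suppose $\varphi\neq0$. As $\omega$ is big, $J:=\varphi\bar\varphi\omega>0$. Put
$$\beta=f_*(\varphi\bar\varphi),\qquad \sigma=f_*(\varphi\bar\gamma),\qquad \sigma_1=f_*(\varphi\gamma).$$
Then $f_*(\alpha\bar\varphi)=\beta+\bar\sigma$. The components of types $(3,1)$ and $(2,2)$ of~\eqref{R1} for~$\bar\varphi$, and of~\eqref{R2}, read
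\begin{align}
\varphi f^*\beta&=0, & \varphi\bar\varphi&=\varphi f^*\bar\sigma+\gamma f^*\beta,\label{A}\\
2\varphi\gamma&=-\varphi\omega, & \gamma^2+2\varphi\varphi'&=-\gamma\omega.\label{B}
\end{align}
It follows that $\beta^2=0$, that $\varphi\bar\varphi\gamma=-J/2$, and that $c:=\beta f_*(\gamma^2)$ equals $-\beta f_*(\gamma\omega)$. Multiplying the second equality of~\eqref{A} by $\gamma$, by $\omega$ and by $\bar\gamma$ gives
$$-J/2=\sigma_1\bar\sigma+c,\qquad J=-2\sigma_1\bar\sigma-c,\qquad -J/2=\sigma\bar\sigma+\beta f_*(\gamma\bar\gamma).$$
Hence $c=0$ and $\sigma_1\bar\sigma=-J/2$. The real class $m=(\gamma-\bar\gamma)/2i$ has degree $0$ on the fibres, and $\mu:=f_*(\varphi m)$ equals $(\sigma_1-\sigma)/2i$. We find
$$-4\beta f_*(m^2)=J+2\sigma\bar\sigma,\qquad 4\mu\bar\mu=\sigma_1\bar\sigma_1+\sigma\bar\sigma+J .$$
Lemma~\ref{cs} below then gives $J+2\sigma_1\bar\sigma_1\leq0$, which is absurd.
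\end{proof}

\begin{lem}\label{cs}
Let $\varphi$ be a holomorphic $2$-form on $V$ such that $\beta=f_*(\varphi\bar\varphi)$ satisfies $\beta^2=0$. Let $m$ be a real $(1,1)$-class of degree $0$ on the general fibre, and let $\mu=f_*(\varphi m)$. Then $2\mu\bar\mu\leq-\beta f_*(m^2)$.
\end{lem}

\begin{proof}
Let $B_1\subset B$ be a dense Zariski open subset over which $f$ is smooth. We view $\beta$ as a closed positive current, smooth on~$B_1$. For any such current $S$ of type $(1,1)$,
\begin{equation}\label{mass}
\int_{B_1}\beta\wedge S\leq[\beta]\cdot[S],
\end{equation}
because the right-hand side is the total mass of the positive measure $\varphi\wedge\bar\varphi\wedge f^*S$. Taking $S=\beta$ shows that the form $\beta$ has rank $\leq1$ on~$B_1$.

Let $m_0$ be a smooth real $(1,1)$-form representing~$m$. Choose a smooth real function $u$ on $f^{-1}(B_1)$ such that $m_1=m_0+dd^cu$ vanishes on the fibres, and put $S=-f_*(m_1^2)$. In local coordinates $t_1,t_2$ on~$B_1$, and modulo terms of degree~$2$ along the base, write
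$$\varphi=\sum_j dt_j\wedge\eta_j,\qquad m_1=\sum_j(dt_j\wedge\bar\zeta_j+d\bar t_j\wedge\zeta_j),$$
with $(1,0)$-forms $\eta_j,\zeta_j$ on the fibres. In terms of the $L^2$ product on the fibres,
$$\beta=\sum_{j,k}(\eta_j,\eta_k)\,i\,dt_j\wedge d\bar t_k,\qquad S=2\sum_{j,k}(\zeta_k,\zeta_j)\,i\,dt_j\wedge d\bar t_k\geq0 .$$
For reasons of type, $f_*(\varphi\wedge dd^cu)=0$, so the holomorphic $2$-form $\mu$ equals $f_*(\varphi\wedge m_1)$ on~$B_1$. At a given point, choose the coordinates so that $\eta_2=0$. Then $\mu=\pm(\eta_1,\zeta_2)\,dt_1\wedge dt_2$, and the Cauchy--Schwarz inequality gives $2\mu\wedge\bar\mu\leq\beta\wedge S$.

In view of~\eqref{mass}, it remains to extend $S$ to a closed positive current in the class $-f_*(m^2)$. On $B_1$ we have $S=-f_*(m_0^2)-dd^ch$, where $h=f_*(um_0)=f_*(du\wedge d^cu)\geq0$. Choose a K\"ahler form $H$ with $H^2+m_0^2\geq0$, and put $S_1=f_*(H^2)$ and $S_2=f_*(H^2+m_0^2)$. Then $S_1-dd^ch=S+S_2\geq0$ on~$B_1$. As $-h$ is bounded above, the Riemann extension theorem for plurisubharmonic functions extends $S_1-dd^ch$ to a closed positive current on~$B$ in the class of~$S_1$. Subtracting~$S_2$, which has no mass outside~$B_1$, yields the required extension.
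\end{proof}

Fix an embedding $\Ql\subset\C$ and write $\alpha=x+iy$ with $x,y$ real. By Proposition~\ref{hodge}, these are real divisor classes on~$V$. Put
$$\varepsilon=f_*(\alpha\bar\alpha),\qquad \Theta=\omega+2x-f^*\varepsilon .$$
The class $\Theta$ comes from~$\sX'$. By~\eqref{R2}, and by~\eqref{R1} for $\bar\alpha$, we have $\Theta\alpha=0$, and hence $\Theta x=0$.

\begin{prop}\label{nef}
The class $\Theta$ is nef, and $\Theta^3>0$.
\end{prop}

\begin{proof}
Let $C\to B$ be a nonconstant morphism from a smooth projective curve. Let $Z$ be the minimal resolution of the normalisation of the irreducible component of $\sX'_C$ which contains~$U_C$. Then $Z\to C$ is a family of connected nodal curves, and $\omega$ pulls back to $\omega_{Z/C}(R)$, where $R$ is the preimage of the double curves of~$\sX'_C$.

On $Z$, the classes $x$ and $y$ have type $(1,1)$ and degrees $1$ and $0$ on the fibres. By the Hodge index theorem, $y^2\leq0$. By~\eqref{R2}, $\omega x=y^2-x^2$. If $x^2$ were positive, $x$ would lie in the positive cone and we would have $\omega x\geq0$, a contradiction. Thus $\varepsilon\cdot C=x^2+y^2\leq0$, and $-\varepsilon$ is nef.

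Let $\xi\colon C\to\sX'$ lift $C\to B$. If $\xi$ avoids~$U$, then $x\cdot\xi=0$, so $\Theta\cdot\xi\geq0$. Otherwise $\xi$ is a section of $Z$ not contained in~$R$. Adjunction and the Hodge index theorem then give
\begin{equation}\label{height}
\Theta\cdot\xi=R\cdot\xi-(\xi-x)^2-y^2\geq0 ,
\end{equation}
each of the three terms being nonnegative. On a component of a fibre of $\sX'\to B$, the class $x$ has degree $0$ or~$1$. Hence $\Theta$ is nef.

Finally, $\Theta x=0$ gives $\Theta^3=\Theta(\omega-f^*\varepsilon)^2$. This is positive because $\omega-f^*\varepsilon$ is nef and big, while $\Theta$ is nef and nonzero.
\end{proof}

For semiample classes, the next lemma goes back to Luo~\cite{Luo}; see~\cite{Hu} for general results of this kind. We include a proof.

\begin{lem}\label{kernel}
Let $\Theta,x\in\NS(V)\otimes\R$, with $\Theta$ nef, $\Theta^3>0$ and $\Theta x=0$. Then $x$ is a linear combination of prime divisors on which $\Theta$ is numerically trivial.
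\end{lem}

\begin{proof}
By \cite[Theorem~3.17]{Bou} and \cite[Theorem~1.1]{CT}, the class $\Theta$ contains a K\"ahler current $S$ with analytic singularities exactly along its null locus~$A$. The divisorial components $E$ of $A$ satisfy $\Theta^2E=0$.

Let $H$ be a K\"ahler form, and let $\chi$ be a closed $4$-form with compact support in $V\setminus A$. For $t>0$, the K\"ahler class $\Theta+tH$ contains a K\"ahler form $\Omega_t$ equal to $S+tH$ near the support of~$\chi$. Indeed, as in~\cite{DP}, take the regularised maximum of the potential of $S+tH$ and of a K\"ahler potential lowered by a large constant. By the Hodge--Riemann relations, the squared $L^2$ norm of the $\Omega_t$-harmonic representative of $x$ is a universal linear combination of $x^2\Omega_t$ and $(x\Omega_t^2)^2/\Omega_t^3$. It thus tends to $0$ with~$t$. The metrics $\Omega_t$ converge near the support of~$\chi$, so $x\cdot[\chi]=0$.

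Hence $x$ vanishes on $V\setminus A$. We may write $x=x_+-x_-$, with effective divisors $x_\pm$ supported on $A$ and without common component. Then $\Theta^2x_\pm=0$ and $\Theta x_\pm^2=\Theta x_+x_-\geq0$. By~\eqref{hodgeindex}, $\Theta x_\pm H=0$ for ample~$H$. As $\Theta$ is nef, it is numerically trivial on each component of~$x_\pm$.
\end{proof}

\begin{thm}\label{weak}
Let $K$ be the function field of a complex surface and let $X$ have variation~$2$. If $\pi_1^\ell(X)\to G_K$ has a section, then $X(K)\neq\varnothing$.
\end{thm}

\begin{proof}
As $x$ has degree $1$ on the fibres, Proposition~\ref{nef} and Lemma~\ref{kernel} provide a prime divisor of $\sX'$ which dominates $B$ and on which $\Theta$ is numerically trivial. Suppose that there are two such divisors, or that one of them has degree $>1$ over~$B$. Over a finite cover $C$ of a general curve of~$B$, we then get distinct sections $\xi,\xi'$ with $\Theta\cdot\xi=\Theta\cdot\xi'=0$. By~\eqref{height}, $(\xi-x)^2=(\xi'-x)^2=0$, so $(\xi-\xi')^2=0$ by the Hodge index theorem. But $\xi^2$ and $\xi'^2$ are negative, as the family over $C$ is not isotrivial. Hence $\xi\cdot\xi'<0$, which is absurd.

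The divisor is thus unique, and it defines a point of $X(K')$. The class $\alpha$ is canonical, so $\Theta$ is invariant under $\mathrm{Gal}(K'/K)$. Therefore the point lies in~$X(K)$.
\end{proof}

\section{Rational points and sections}\label{secmain}

\begin{thm}\label{main}
Let $k$ be a field of characteristic~$0$, let $K$ be a finitely generated extension of~$k$, and let $X$ be a smooth proper geometrically connected curve of genus $\geq2$ over~$K$, of variation $\geq2$ over~$k$. For every nonempty set of primes~$\Sigma$, the map $X(K)\to\Sec^\Sigma(X/K)$ is bijective.
\end{thm}

\begin{proof}
We take $\ell\in\Sigma$. By the Manin--Grauert theorem, each neighbourhood of a section has finitely many rational points. If all neighbourhoods have a rational point, the inverse limit of these finite sets is nonempty, and the section comes from a point. (This is the limit argument of Nakamura and Tamagawa; see \cite[\S2]{Tam}.) To prove surjectivity over~$K$, it thus suffices to show that any curve of variation $\geq2$ over $K$ which has a section has a point.

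Assume first that $k=\C$ and that $K$ has transcendence degree~$2$. Surjectivity follows from Theorem~\ref{weak}. Let $a,a'\in X(K)$ induce the same pro-$\ell$ section. Descend $X$, $a$ and $a'$ to the function field $K_0$ of a surface over a finitely generated subfield of~$\C$. The image $H$ of $G_K$ in $G_{K_0}$ is normal, and we may assume that the sections $s_a$, $s_{a'}$ over $K_0$ agree on~$H$. For $\tau\in G_{K_0}$, the element $s_a(\tau)^{-1}s_{a'}(\tau)\in\Delta$ centralises $s_a(H)$. By Proposition~\ref{irred}, applied over a general curve in the surface, it is trivial. Hence $s_a=s_{a'}$. Over a field finitely generated over~$\Q$, distinct points have nonconjugate pro-$\ell$ sections \cite[Theorem~19.1]{Mo1}, so $a=a'$.

Assume next that $k$ is algebraically closed and that $K=k(B)$ for a surface~$B$. The group $G_K$ is the inverse limit, with surjective transition maps, of the groups $G_{k_1(B)}$, where $k_1$ ranges over the sufficiently large countable algebraically closed subfields of~$k$. Any given point or section therefore descends to some~$k_1(B)$. Embed $k_1$ in~$\C$. The set $X(\C(B))$ is finite, so it equals $X(k_1(B))$. Injectivity, and the existence of a point whenever there is a section, now follow from the previous case.

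In general, choose a transcendence basis $t_1,\dots,t_n$ of $K/k$ such that $t_1$ and $t_2$ lie in the field of moduli of~$X$. Let $k'$ be an algebraic closure of $k(t_3,\dots,t_n)$. The compositum $L=Kk'$ is Galois over~$K$ and has transcendence degree $2$ over~$k'$, and $X_L$ has variation $2$ over~$k'$. So the theorem holds for~$X_L$, which gives injectivity over~$K$. A section over $K$ determines a unique point of $X(L)$. By uniqueness this point is invariant under $\mathrm{Gal}(L/K)$, so $X(K)\neq\varnothing$.
\end{proof}

\begin{cor}\label{sharp}
Let $k$ be algebraically closed of characteristic~$0$, and let $X$ be a smooth proper geometrically connected curve of genus $\geq2$ over a finitely generated extension $K$ of~$k$. The map $X(L)\to\Sec(X_L/L)$ is bijective for every finite extension $L/K$ if and only if $X$ has variation $\geq2$.
\end{cor}

\begin{proof}
Sufficiency is Theorem~\ref{main}. If the variation is~$0$, then $X$ becomes constant over some~$L$, and all constant points induce the same section. If it is~$1$, then for some $L$ the curve $X_L$ comes from a subfield $L_1$ of transcendence degree~$1$ which is algebraically closed in~$L$. The quotient $G_{L_1}$ of $G_L$ is free of infinite rank, so there are infinitely many classes of sections, whereas $X(L)$ is finite.
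\end{proof}

\begin{cor}
Let $K/k$ be as in Theorem~\ref{main}, and let $X$ be an affine hyperbolic curve over $K$ whose compactification, marked by the points at infinity, has variation $\geq2$. Every section of $\pi_1(X)\to G_K$ comes from a rational point of~$X$ or lies in a decomposition group of a rational point at infinity.
\end{cor}

\begin{proof}
Consider the neighbourhoods $Y$ which are geometrically Galois, have genus $\geq2$ and ramify at every point at infinity. They are cofinal. The smooth compactification $\overline Y$ determines the marked curve up to finitely many possibilities, so it has variation $\geq2$. By Theorem~\ref{main}, the finite sets $\overline Y(K)$ are nonempty. A point of their inverse limit is fixed by the image of the section.
\end{proof}

\begin{rmks}
(i) Combined with Hain's determination~\cite{Hai} of the rational points of the generic pointed curve of genus $g\geq3$, Theorem~\ref{main} extends the classification of its sections in~\cite{LW1} to every constant field of characteristic~$0$.

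(ii) Our argument says nothing about curves of variation $\leq1$, and in particular about curves over number fields. By Corollary~\ref{sharp}, any proof in those cases has to use the arithmetic of~$k$. Over number fields, the pro-$\ell$ statement is in fact false in general, as Hoshi~\cite{Hos} has shown.
\end{rmks}

\end{document}
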